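\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\mathrm i}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bG}{\mathbf G}
\newcommand{\sT}{\mathsf T}
\newcommand{\sH}{\mathsf H}
\newcommand{\fn}{\mathfrak n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}

\begin{document}
\title{On weak interaction between several ground states\\ and a trapping potential}
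\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cuccagna and Maeda found the long time behavior of a ground state of the 3D NLS that interacts weakly with a potential having one eigenvalue. We treat any number of ground states with distinct velocities, and potentials that have many eigenvalues or carry a large ground state. Internal modes are allowed under the Fermi golden rule, the nonlinearity may be energy critical, and the radiation may be large in $H^1$. Without potential, this is the asymptotic stability of multi--solitons in the energy space. It follows that resolution into such ground states survives $H^1$ perturbations of the initial datum, however strong the interactions at finite times.
\end{abstract}

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{NLSP}
\im u_t=-\Delta u+V(x)u+f(u),\qquad f(u)=\beta(|u|^2)u,\qquad (t,x)\in\R\times\R^3,
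\end{equation}
with $V$ a real Schwartz function and $\beta$ as follows.
\begin{itemize}
\item[(H1)] $\beta\in C^\infty(\R,\R)$ and $\beta(0)=0$.
\item[(H2)] For some $p\in[3,5]$ and all $k\ge0$, $\big|\frac{d^k}{ds^k}\beta(s^2)\big|\le C_k|s|^{p-k-1}$ for $|s|\ge1$.
\end{itemize}
An exponent $p<3$ can always be replaced by $3$. Data in $H^1$ give local solutions in $C_tH^1\cap L^2_tW^{1,6}$. These depend continuously on the data and extend as long as this norm stays finite, see \cite{Ca}. Far from the origin \eqref{NLSP} is close to
\begin{equation}\label{NLS}
\im u_t=-\Delta u+f(u),
\end{equation}
whose Galilei symmetry we express through the operators
\[
g_{\vartheta,y,v}h(x)=e^{\im\vartheta+\frac\im2v\cdot(x-y)}h(x-y).
\]
We put $\la h,k\ra=\operatorname{Re}\int h\bar k$ and $\Omega(h,k)=\la\im h,k\ra$.

A \emph{ground state} of \eqref{NLSP} is a member $\phi=\phi_{\omega_*}$, $\omega_*>0$, of a smooth family of positive Schwartz solutions of
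\[
-\Delta\phi_\omega+V\phi_\omega+\omega\phi_\omega+f(\phi_\omega)=0 .
\]
For \eqref{NLS} we drop $V$, here and in the next formula, and take $\phi_\omega$ radial. The linearization at $\phi$ is the real linear operator
\begin{equation}\label{eq:L}
\cL=\im(\Delta-\omega_*)+W,\qquad Wh=-\im\big(Vh+f'(\phi)h\big).
\end{equation}
Let $N_g$ be the real span of $\im\phi$ and $\partial_\omega\phi$ and, in the case of \eqref{NLS}, of $\partial_{x_a}\phi$ and $\im x_a\phi$, $a=1,2,3$. Our hypotheses on a ground state are these.
\begin{itemize}
\item[(H3)] $\frac d{d\omega}\|\phi_\omega\|_{L^2}^2\ne0$ at $\omega_*$, and $\Omega(\cL h,h)\ge c\|h\|_{H^1}^2$ for $h$ that is $\Omega$--orthogonal to $N_g$.
\item[(H4)] The nonzero eigenvalues of the complexification of $\cL$, repeated according to multiplicity, are $\pm\im\lambda_1,\dots,\pm\im\lambda_n$, with $n\ge0$ and $0<\lambda_l<\omega_*$. The points $\pm\im\omega_*$ are not resonances.
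\item[(H5)] $\lambda\cdot\alpha\ne\omega_*$ for all $\alpha\in\mathbb N_0^n$.
\item[(H6)] The Fermi golden rule \eqref{eq:FGR} of Sect.~\ref{sec:prof} holds. This is void if $n=0$.
\end{itemize}
For \eqref{NLS}, (H3) follows from the usual conditions for orbital stability, that is (H5)--(H6) of \cite{CM}, see \cite{W}.

Each simple eigenvalue $e_l<0$ of $-\Delta+V$, with eigenfunction $\varphi_l$, generates small standing waves $e^{-\im E_{l,w}t}Q_{l,w}$ of \eqref{NLSP}, where $w\in\C$ and $Q_{l,w}=w\varphi_l+O(|w|^3)$. By \cite{GNT,CM1,CM2}, a small $H^1$ solution is asymptotic to one of them plus a free wave under the next hypothesis.
\begin{itemize}
\item[(H7)] $0$ is neither an eigenvalue nor a resonance of $-\Delta+V$. If there are at least two eigenvalues, they are simple and rationally independent, and the Fermi golden rule \eqref{eq:FGRS} holds.
\end{itemize}

We study $N\ge1$ moving ground states $\phi_1,\dots,\phi_N$ of \eqref{NLS}, with frequencies $\omega_{j*}$, together with a trapped state $\phi_0$ of one of two kinds:
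\begin{itemize}
\item[(L)] $\phi_0$ is a ground state of \eqref{NLSP}, of any size, satisfying (H3)--(H6);
\item[(S)] $\phi_0=0$ and (H7) holds.
\end{itemize}
If $V=0$, the index $0$ is to be omitted everywhere. The initial datum is
\begin{equation}\label{eq:data}
u_0=\sum_{j=0}^Ng_{\vartheta_{j*},y_{j*},v_{j*}}\phi_j+h_0,\qquad y_{0*}=v_{0*}=0,\qquad h_0\in H^1,
\end{equation}
with pairwise distinct velocities $v_{j*}$. We measure $h_0$ by
\[
\|h\|_{\mathcal D}=\|e^{\im t\Delta}h\|_{L^2_t(\R_+,L^6)}+\|e^{\im t\Delta}h\|_{L^\infty_t(\R_+,L^3\cap L^{p+1})},
\]
adding $\|\nabla e^{\im t\Delta}h\|_{L^2_t(\R_+,L^6)}$ if $p=5$. We have $\|h\|_{\mathcal D}\lesssim\|h\|_{H^1}$, and $\|e^{\im T\Delta}h\|_{\mathcal D}\to0$ as $T\to+\infty$ for every $h\in H^1$. For $p<5$ the norm is invariant under all $g_{\vartheta,y,v}$.

Choose $\nu\in(0,1]$ with $2\nu\le|v_{j*}-v_{k*}|$ for $j\neq k$. Let $d_{jk}$ be the distance of the origin from the cone
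\[
\mathsf C_{jk}=\{y_{j*}-y_{k*}+tv:\ t\ge0,\ |v-(v_{j*}-v_{k*})|\le\nu\},
\]
and set
\begin{equation}\label{eq:eps}
\epsilon=\|h_0\|_{\mathcal D}+\sum_{j<k}\frac1{|v_{j*}-v_{k*}|\,(1+d_{jk})},\qquad \mathbf v=1+\max_j|v_{j*}|.
\end{equation}
The sum is small when each pair either stays far apart or has a large relative speed. A pair $(a,b)$ is \emph{admissible} if $2/a+3/b=3/2$ and $2\le b\le6$.

\begin{theorem}\label{thm:main}
Assume {\rm(H1)--(H2)}, let $\phi_1,\dots,\phi_N$ satisfy {\rm(H3)--(H6)}, and assume {\rm(L)} or {\rm(S)}. There are $\varepsilon_0,C>0$ such that, if $\epsilon\le\varepsilon_0\nu$, the solution of \eqref{NLSP} with datum \eqref{eq:data} exists for all $t\ge0$ and
\begin{equation}\label{eq:scatt}
\lim_{t\to+\infty}\Big\|u(t)-\psi(t)-\sum_{j=1}^Ng_{\vartheta_j(t),y_j(t),v_{j+}}\phi_{j,\omega_{j+}}-e^{\im t\Delta}h_+\Big\|_{H^1}=0 .
\end{equation}
Here $h_+\in H^1$, the functions $\vartheta_j,y_j$ are $C^1$, $\dot y_j\to v_{j+}$, $\dot\vartheta_j\to\omega_{j+}+|v_{j+}|^2/4$, and
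\[
|\omega_{j+}-\omega_{j*}|+|v_{j+}-v_{j*}|+\|h_+-h_0\|_{L^2}\le C\epsilon .
\]
In case {\rm(L)}, $\psi(t)=e^{\im\vartheta_0(t)}\phi_{0,\omega_{0+}}$ with $|\omega_{0+}-\omega_{0*}|\le C\epsilon$. In case {\rm(S)}, $\psi(t)=Q_{l,w(t)}$ for a single $l$, and $|w(t)|$ has a limit, which is at most $C\epsilon$; if there are no eigenvalues, $\psi=0$.

Moreover, with the profiles $\Phi_j$ of Sect.~\ref{sec:prof}, which satisfy $\Phi_j(q_{j*})=\phi_j$, for all $t\ge0$
\[
u(t)=\sum_{j=0}^Ng_{\vartheta_j(t),y_j(t),v_j(t)}\Phi_j(q_j(t))+e^{\im t\Delta}h_0+R(t),
\]
where $|q_j(t)-q_{j*}|+|v_j(t)-v_{j*}|\le C\epsilon$ and, for admissible $(a,b)$,
\begin{equation}\label{eq:Str}
\|R\|_{L^a_t(\R_+,L^b)}\le C\epsilon,\qquad \|\nabla R\|_{L^a_t(\R_+,L^b)}\le C(\mathbf v\epsilon+\|\nabla h_0\|_{L^2}).
\end{equation}
For $p<5$, the constants $\varepsilon_0$ and $C$ depend only on $\beta$, $V$ and the $\phi_j$. For $p=5$ they also depend on an upper bound for $\mathbf v$.
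\end{theorem}

Since $h_0$ need not be small in $H^1$, we can restart the theorem at a late time. This removes the assumption of weak interaction in the following sense.

\begin{corollary}\label{cor:open}
Let $\beta$, $V$, $\phi_j$, $v_{j*}$ and $\nu$ be as above. Suppose that a solution $u$ on $[0,\infty)$ satisfies \eqref{eq:scatt} with $\omega_{j+}=\omega_{j*}$, $v_{j+}=v_{j*}$, $y_j(t)/t\to v_{j*}$ and an arbitrary $h_+\in H^1$. In case {\rm(L)} let $\psi(t)=e^{\im\vartheta_0(t)}\phi_0$. In case {\rm(S)} let $\limsup\|\psi(t)\|_{H^1}\le c\nu$, with $c$ a small multiple of $\varepsilon_0$. Then every solution that starts close enough to $u(0)$ in $H^1$ is global for $t\ge0$ and has a resolution \eqref{eq:scatt} with $N$ moving ground states.
\end{corollary}

The main theorem of Cuccagna and Maeda \cite{CM}, which followed their work \cite{CM0} on non--trapping potentials, is the case $N=1$, (S), one eigenvalue, $p<5$, speed larger than $1$, and $h_0$ small in $H^1$ in the frame of the ground state. With $\nu=\frac12\sin\varepsilon_1$, where $\varepsilon_1\le\pi/2$ is their aperture, their small parameter dominates \eqref{eq:eps} up to a constant. They also assume that the $\lambda_l$ have constant multiplicities and satisfy no low order integer relations. We need neither assumption; for a single ground state Bambusi \cite{B} had already dispensed with the second. In the bound for $\nabla R$ we do not claim a constant independent of the speed.

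Deng, Soffer and Yao \cite{DSY} later allowed a change of velocity of order one, for one narrow soliton without internal modes and a positive bump potential. For several ground states in dimension three, the asymptotic stability theorems known to us are those of Perelman \cite{P} and of Rodnianski, Schlag and Soffer \cite{RSS2}. Both exclude internal modes and require perturbations small in norms that control $L^1$. Martel, Merle and Tsai \cite{MMT} proved orbital stability in $H^1$ under a lower bound on the relative speeds. The recent papers \cite{ChM}, in dimension one, and \cite{BLM}, with a repulsive potential, concern unstable ground states. To our knowledge Theorem \ref{thm:main} is new already for $V=0$ and $N=2$.

We do not remove the spectral hypotheses or the Fermi golden rule. They are the conditions under which each component alone is known to be asymptotically stable \cite{Cu2,Cu3,B,CM2}, and whether the result holds without them remains open. Equal velocities are not covered, and for $p=5$ we obtain no uniformity for large speeds.

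The discrete modes are described by the refined profiles of Cuccagna and Maeda \cite{CM2,CM3}. We do not prove Strichartz estimates for a charge transfer model. We write Duhamel's formula with the free group and show that the field produced by one component is negligible at the others. Each component then solves an autonomous problem with a small incoming wave. The splitting into slow and fast waves used for this comes from \cite{RSS1}, and the comparison of a modulated flow with an autonomous one in local norms follows Beceanu \cite{Be}. For $p<5$ the bootstrap involves no derivative of the radiation, which is why the constants do not depend on the velocities.

We end with some notation. We write $r=p+1$, $\la x\ra=(1+|x|^2)^{1/2}$ and $L^{2,\kappa}=\la x\ra^{-\kappa}L^2$. For a Schwartz function, $O(\cdot)$ refers to finitely many sufficiently high seminorms. Implicit constants have the same dependence as $C$ in Theorem \ref{thm:main}. Strichartz estimates always refer to $e^{\im t\Delta}$ and include the endpoint \cite{KT}.

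\section{The Ansatz}

Until Sect.~\ref{sec:mod} we look at one component and omit the index $j$. Let
\[
F(u)=\im\Delta u-\im Vu-\im f(u),
\]
with $V$ omitted if $j\ge1$. The corresponding energy $\mathbf E$ satisfies $d\mathbf E(u)h=\Omega(F(u),h)$. The symmetry group $G$ consists of all $g_{\vartheta,y,v}$ if $j\ge1$, of the phases in case (L), and of the identity in case (S). For $\gamma=(\gamma_0,\gamma',\gamma'')\in\R\times\R^3\times\R^3$ put
\[
\Diamond_\gamma h=\im\gamma_0h-\gamma'\cdot\nabla h+\tfrac\im2(\gamma''\cdot x)h,
\]
keeping only the components tangent to $G$. Along a path $g(t)\in G$, a direct computation gives
\begin{equation}\label{eq:gal}
\begin{aligned}
&\partial_t(gh)-F(gh)=g\big(\partial_th-F(h)+\Diamond_\gamma h\big),\\
&\gamma=\big(\dot\vartheta-\tfrac12v\cdot\dot y+\tfrac14|v|^2,\ \dot y-v,\ \dot v\big).
\end{aligned}
\end{equation}
Paths with $\gamma=0$ are called \emph{free motions}. They commute with $\partial_t-\im\Delta$, and multiplying $g(t)$ on the left by a free motion does not change $\gamma$.

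\subsection{Linearized operator and its discrete modes}

Consider a ground state. The space $N_g$ is invariant under $\cL$ and, by (H3), symplectic. On its $\Omega$--orthogonal complement $\cL$ is skew--symmetric for the positive form $\Omega(\cL\cdot,\cdot)$. So the nonzero eigenvalues are semisimple, and there is an injective real linear map $\Psi$ from $\C^n$ to Schwartz functions with
\[
\cL\Psi z=\Psi(-\im\lambda z),\qquad \lambda z=(\lambda_1z_1,\dots,\lambda_nz_n).
\]
Let $P_d$ be the symplectic projection onto $N_g\oplus\Psi\C^n$, and $P_c=1-P_d$. On the range of $P_c$ the spectrum of $\cL$ is $\{\im s:s\in\R,\ |s|\ge\omega_*\}$.

In case (S) we take $\phi=0$ and $\omega_*=0$ in \eqref{eq:L}, and $P_d$ is the projection onto the eigenfunctions of $-\Delta+V$.

The absence of embedded eigenvalues and threshold resonances is used only through the following known estimate. See \cite{JK} for case (S), and \cite{Cu1,RSS1,Cu2} for ground states.

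\begin{proposition}\label{prop:decay}
For $\kappa$ large enough, $\|e^{t\cL}P_c\|_{L^{2,\kappa}\to L^{2,-\kappa}}\le C\la t\ra^{-3/2}$.
\end{proposition}

We fix one $\kappa\ge3$ that works for all components.

\subsection{Refined profiles and the Fermi golden rule}\label{sec:prof}

For a ground state let $q=(\omega,z)\in\R\times\C^n$ and $q_*=(\omega_*,0)$. Let $\mathbf M$ be the finite set of minimal elements of $\{\alpha\in\mathbb N_0^n:\lambda\cdot\alpha>\omega_*\}$, and put
\[
Z=(z^\alpha)_{\alpha\in\mathbf M},\qquad A=-\im\operatorname{diag}(\lambda\cdot\alpha)_{\alpha\in\mathbf M}.
\]
If $\ell$ is the least integer with $\ell\min_l\lambda_l>\omega_*$, then $|z|^\ell\lesssim|Z|\lesssim|z|^2$ near $0$. Given a function $\Phi(q)$ and a vector $\tau=(\tau_\gamma,\tau_q)$, we write
\[
\sT(q)\tau=\Diamond_{\tau_\gamma}\Phi(q)+D_q\Phi(q)\tau_q .
\]

\begin{definition}\label{def:prof}
A \emph{profile} is a pair of smooth maps near $q_*$, a Schwartz valued $\Phi$ and a vector $X^0=(X^0_\gamma,X^0_\omega,X^0_z)$, with these properties.
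\begin{itemize}
\item[(1)] $\Phi(\omega,0)=\phi_\omega$, $D_z\Phi(q_*)=\Psi$ and $X^0(\omega,0)=((\omega,0,0),0,0)$.
\item[(2)] $X^0_z$ is a polynomial in $(z,\bar z)$ that commutes with the flow $z\mapsto e^{-\im t\lambda}z$, and $D_zX^0_z(q_*)=-\im\lambda$.
\item[(3)] $F(\Phi)-\sT X^0=\bG^0(q)Z+O(|z|^{\ell+1})$, where $\bG^0(q)$ is smooth in $q$ and real linear in $Z$.
\end{itemize}
\end{definition}

Profiles exist by Appendix \ref{app}. If $n=0$ we just take $\Phi=\phi_\omega$. Put $\bG=P_c\bG^0(q_*)$, $\bG'=\bG A$, and
\begin{equation}\label{eq:Y}
\begin{aligned}
YZ&=\int_0^\infty e^{s\cL}\bG e^{-sA}Z\,ds\in L^{2,-\kappa},\\
\Gamma(Z)&=-\lim_{T\to\infty}\frac1T\int_0^T\Omega(Ye^{tA}Z,\bG'e^{tA}Z)\,dt .
\end{aligned}
\end{equation}
Hypothesis (H6) says that for some profile, which we fix, there is $c>0$ with
\begin{equation}\label{eq:FGR}
\Gamma(Z(z))\ge c|Z(z)|^2\quad\text{for $z$ near $0$.}
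\end{equation}

\begin{remark}
Write $\dot h=\cL h$ as $\im\partial_t(h,\bar h)=\mathcal H(h,\bar h)$, and $\bG Z=\sum(z^\alpha G_\alpha^++\bar z^\alpha G_\alpha^-)$. Then, with $\sigma_3=\operatorname{diag}(1,-1)$,
\[
\Gamma=\sum_{\Lambda}\Lambda\operatorname{Im}\big((\mathcal H-\Lambda-\im0)^{-1}G_\Lambda,\sigma_3G_\Lambda\big)_{L^2},\qquad G_\Lambda=\sum_{\lambda\cdot\alpha=\Lambda}z^\alpha(G^+_\alpha,\overline{G^-_\alpha}).
\]
Up to a constant this is the expression in (H11) of \cite{CM}. There the profile is the submanifold on which the continuous variable of the normal form vanishes.
\end{remark}

In case (S) let $\mathbf e=(e_1,\dots,e_n)$ list the eigenvalues, and let $q=z\in\C^n$ and $q_*=0$. For $\alpha\in\mathbb Z^n$, $z^\alpha$ denotes the monomial in which a negative power of $z_l$ is read as the positive power of $\bar z_l$. Now $\mathbf M$ consists of those $\alpha$ with $\sum\alpha_l=1$ and $\alpha\cdot\mathbf e>0$ for which $(|\alpha_1|,\dots,|\alpha_n|)$ is minimal. This set is finite. Again $Z=(z^\alpha)_{\alpha\in\mathbf M}$. We quote the refined profile of \cite[Proposition 1.11]{CM2}. For $n\le1$ we have $\mathbf M=\emptyset$, and the statement reduces to \cite[Proposition 1.1]{CM}.

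\begin{proposition}\label{prop:small}
There are Schwartz functions $G_\alpha$, smooth real functions $\varpi_l(z)=e_l+O(|z|^2)$, and a map $\Phi(z)=\sum z_l\varphi_l+O(|z|^3)$, smooth near $0$ in any preassigned weighted Sobolev norm, such that $\Phi(e^{\im\theta}z)=e^{\im\theta}\Phi(z)$ and
\[
F(\Phi(z))-D\Phi(z)(-\im\varpi z)=-\im\sum_{\alpha\in\mathbf M}z^\alpha G_\alpha+O(|z|^2|Z|).
\]
On the $l$--th coordinate axis $\Phi$ equals $Q_{l,z_l}$.
\end{proposition}

The Fermi golden rule in (H7) is that of \cite{CM2}:
\begin{equation}\label{eq:FGRS}
\operatorname{Im}\big((-\Delta+V-\alpha\cdot\mathbf e-\im0)^{-1}G_\alpha,G_\alpha\big)_{L^2}>0\quad\text{for all }\alpha\in\mathbf M .
\end{equation}
In case (S) we put
\[
X^0=-\im\varpi z,\quad A=-\im\operatorname{diag}(\alpha\cdot\mathbf e),\quad \bG Z=-\im P_c\sum z^\alpha G_\alpha,\quad \bG'=-\im\bG,
\]
and define $Y$ and $\Gamma$ by \eqref{eq:Y}. The numbers $\alpha\cdot\mathbf e$ are distinct, so $\Gamma$ is the sum of the quantities \eqref{eq:FGRS} multiplied by $|z^\alpha|^2$. Thus \eqref{eq:FGR} holds in this case too.

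\subsection{The reduced flow}

In all cases $\sT(q_*)$ is an isomorphism onto the range of $P_d$. So for $q$ near $q_*$ we can define smooth $X(q)$ and $\cR(q)$ by
\[
F(\Phi)=\sT X+\cR,\qquad \Omega(\cR,\sT\tau)=0\text{ for all }\tau,
\]
and we have $X=X^0+O(|Z|)$. The immersed manifold $\mathcal M=\{g\Phi(q)\}$ has tangent space $g\operatorname{Ran}\sT(q)$ at $m=g\Phi(q)$. By \eqref{eq:gal}, $\mathbf X(m):=F(m)-g\cR(q)$ is tangent to $\mathcal M$, and along any path in $\mathcal M$
\begin{equation}\label{eq:mu}
\dot m=\mathbf X(m)+g\sT(q)\mu,\qquad \mu:=(\gamma,\dot q)-X(q).
\end{equation}
The derivative of $g\cR(q)$ in the direction $g\sT\tau$ is $g\cR'\tau$, where $\cR'\tau=\Diamond_{\tau_\gamma}\cR+D_q\cR\,\tau_q$.

Let $\cQ(u)=\frac12\|u\|_{L^2}^2$ and $\mathcal P(u)=\frac12\la-\im\nabla u,u\ra$. For a ground state define $E_{\rm gs}$ by $E_{\rm gs}(\cQ(\phi_\omega))=\mathbf E(\phi_\omega)$. We set
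\[
\cK=\begin{cases}\mathbf E-|\mathcal P|^2/\cQ-E_{\rm gs}(\cQ)&\text{if }j\ge1,\\ \mathbf E-E_{\rm gs}(\cQ)&\text{in case (L)},\\ \cQ&\text{in case (S)},\end{cases}
\]
and, for $j\ge1$, $\mathcal V=2\mathcal P/\cQ$. The functionals $\cQ$ and $\cK$ are $G$--invariant, and $\mathcal V(g_{\vartheta,y,v}u)=\mathcal V(u)+v$. Hence, if $\cJ$ is $\cQ$, $\cK$ or a component of $\mathcal V$, there is a smooth $\tau_\cJ(q)$, independent of $g$, with
\begin{equation}\label{eq:tauJ}
d\cJ(m)\,g\sT\tau=\Omega(\sT\tau_\cJ,\sT\tau)\quad\text{for all }\tau.
\end{equation}

\begin{lemma}\label{lem:red}
For $\rho=|q-q_*|$ small the following hold.
\begin{itemize}
\item[(1)] $\cR=\bG Z+O(\rho|Z|)$, $\cR'=O(|z|)$ and $X_\gamma=(\omega_*,0,0)+O(\rho)$.
\item[(2)] $D_zZ\,X_z=(A+B)Z+O(\rho|Z|)$, for a constant nilpotent matrix $B$ commuting with $A$.
\item[(3)] $d\cJ(m)\mathbf X(m)=0$ for each of the above $\cJ$. If $\cJ$ is $\cQ$ or a component of $\mathcal V$, then $\cR'\tau_\cJ=O(|Z|)$.
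\item[(4)] $\cK(m)\sim|z|^2$, $\tau_\cK=O(|z|)$ and $\cR'\tau_\cK=\bG'Z+O(|BZ|+\rho|Z|)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) We obtain $\cR$ by applying to $F(\Phi)-\sT X^0$ a projection that is smooth in $q$ and equals $P_c$ at $q_*$. This gives the first formula. Since $\cR$ is smooth and $O(|z|^2)$, we get the second. The third follows from $X=X^0+O(|Z|)$.

(2) As $D_zZ=O(|z|)$, we may replace $X$ by $X^0$. In case (S) the claim is then clear, with $B=0$.

For a ground state, a monomial $z^{\alpha'}\bar z^{\alpha''}$ in the $l$--th component of $X^0_z$ satisfies $\lambda\cdot(\alpha'-\alpha'')=\lambda_l$. Its contribution to the derivative of $z^\alpha$ is a multiple of $z^{\tilde\alpha}\bar z^{\alpha''}$, where $z^{\tilde\alpha}=z^{\alpha+\alpha'}/z_l$ and $\lambda\cdot\tilde\alpha\ge\lambda\cdot\alpha>\omega_*$. This contribution is $O(|Z|)$, so we may freeze its coefficient at $\omega_*$. It is $O(|z||Z|)$ unless $\alpha''=0$ and $\tilde\alpha\in\mathbf M$, in which case $\lambda\cdot\tilde\alpha=\lambda\cdot\alpha$. The linear part of $X^0_z$ gives $AZ$. The other surviving terms have $|\tilde\alpha|>|\alpha|$, and they define $B$.

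(3) We have $d\mathbf E\,\mathbf X=\Omega(\mathbf X+g\cR,\mathbf X)=0$. The Hamiltonian vector fields of $\cQ$ and, for $j\geq1$, of $\mathcal P$ are $-\im m$ and $-\nabla m$. They are tangent to $\mathcal M$, so $d\cQ$ and $d\mathcal P$ vanish on $g\cR$. They also vanish on $F(m)$, by the conservation laws. This proves the first claim. Since these fields generate symmetries, $\cR'\tau_\cJ$ is a combination of $\im\cR$ and $\nabla\cR$, which proves the second.

(4) In case (S) we have $\cR'\tau_\cQ=-\im\cR$ by gauge covariance, and the claims follow.

For a ground state, $E'_{\rm gs}(\cQ(\phi_\omega))=-\omega$, so $\cK$ and $d\cK$ vanish at every $\phi_\omega$. In particular $\tau_\cK=O(|z|)$. The vector $h=\Psi z$ is $\Omega$--orthogonal to $N_g$, so the first variations of $\cQ$ and, for $j\ge1$, of $\mathcal P$ vanish on it. Hence $d^2\cK(\phi)(h,h)=\Omega(\cL h,h)\gtrsim|z|^2$, and $\cK(m)\sim|z|^2$.

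Finally, $d\cK-d\mathbf E$ is a combination of $d\cQ$ and $d\mathcal P$. So the $q$--component of $\tau_\cK$ is $X_q=O(|z|)$, and $\cR'\tau_\cK=D_q\cR\,X_q+O(|z||Z|)$. We conclude by inserting $\cR=\bG(q)Z+O(|z|^{\ell+1})$, where $\bG(q)$ is smooth with $\bG(q_*)=\bG$, and using (2).
\end{proof}

\subsection{Modulation}\label{sec:mod}

We restore the index $j$. A \emph{decomposition} of $u$ is a representation
\begin{equation}\label{eq:dec}
u=U+\eta,\quad U=\sum_jm_j,\quad m_j=g_j\Phi_j(q_j),\quad \Omega(\eta,g_j\sT_j(q_j)\tau)=0\ \ \forall j,\tau,
\end{equation}
where $g_j=g_{\vartheta_j,y_j,v_j}$. We set
\[
\xi_j=g_j^{-1}\eta,\qquad \Theta=\sum_{j<k}\la y_j-y_k\ra^{-2}.
\]
The parameters are \emph{separated} if $\operatorname{dist}(y_j-y_k,\mathsf C_{jk})\le1$ and $|v_j-v_{j*}|\le\nu/2$ for all $j\neq k$. In that case, for $j\ne k$ and Schwartz functions $h,\tilde h=O(1)$, one integration by parts gives
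\begin{equation}\label{eq:overlap}
|\Omega(g_jh,g_k\tilde h)|\lesssim\la y_j-y_k\ra^{-2}\la v_j-v_k\ra^{-1}\lesssim\min(\Theta,\epsilon).
\end{equation}

\begin{lemma}\label{lem:mod}
Let $\epsilon/\nu$ be small. Then $u_0$ has a separated decomposition with
\begin{gather*}
|q_j-q_{j*}|+|y_j-y_{j*}|+|v_j-v_{j*}|+\|\eta\|_{\mathcal D}+\|\eta-h_0\|_{L^2}\lesssim\epsilon,\\
\|\nabla(\eta-h_0)\|_{L^2}\lesssim\mathbf v\epsilon .
\end{gather*}
If a solution has at time $t_0$ a separated decomposition with $|q_j-q_{j*}|$ and $\|\eta\|_{L^3}$ small, then the decomposition extends uniquely to nearby times with $C^1$ parameters.
\end{lemma}

\begin{proof}
Near given parameters use the coordinates $(g_j\tilde g_j,q_j)$, with $\tilde g_j$ close to the identity. In these coordinates the functions $\Omega(u-U,g_j\sT_j\tau)$ have bounded derivatives of order one and two, uniformly in the given parameters. Their Jacobian has the invertible diagonal blocks $-\Omega(\sT_j\cdot,\sT_j\cdot)$, up to an error $O(\epsilon+\|\eta\|_{L^3})$ by \eqref{eq:overlap}.

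For $u_0$ and the parameters in \eqref{eq:data}, the functions are $O(\|h_0\|_{L^3})=O(\epsilon)$. The inverse function theorem gives a zero at distance $O(\epsilon)$. Then $\eta-h_0$ is a sum of terms $g_jh$ with $h=O(\epsilon)$, whence the bounds. The last claim follows from the implicit function theorem, because $u\in C^1_tH^{-1}$.
\end{proof}

\section{Equations}\label{sec:eq}

In this section the solution has a separated decomposition on a time interval. For a small $\delta\ge\epsilon$ we assume
\[
|q_j-q_{j*}|\le\delta,\qquad \|\eta\|_{L^3\cap L^r}\le\delta .
\]
We put $\fn=\|\eta\|_{L^r+L^6}$. Then $\fn\le\min(\delta,\|\eta\|_{L^6})$ and $\|\xi_j\|_{L^{2,-\kappa}}\lesssim\fn$. From \eqref{NLSP} and \eqref{eq:mu},
\begin{equation}\label{eq:eta0}
\dot\eta=\im\Delta\eta-\im V\eta-\im\big(f(U+\eta)-f(U)\big)-\im\mathcal I+\sum_jg_j(\cR_j-\sT_j\mu_j),
\end{equation}
where $\mathcal I=f(U)-\sum_jf(m_j)+V\sum_{j\ge1}m_j$. By (H1)--(H2) and the boundedness of $U$,
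\begin{equation}\label{eq:taylor}
|f(U+\eta)-f(U)-f'(U)\eta|\lesssim|U||\eta|^2+|\eta|^3+|\eta|^p .
\end{equation}
The norm
\[
\|h\|_{\mathcal A}=\|h\|_{L^2}+\sup_t\|e^{\im t\Delta}h\|_{L^6}\lesssim\|h\|_{H^1}
\]
is invariant under all $g_{\vartheta,y,v}$.

\begin{lemma}\label{lem:I}
We have $\|\mathcal I\|_{\mathcal A}\lesssim\Theta$ and $\|\nabla\mathcal I\|_{L^2}\lesssim\mathbf v\Theta$.
\end{lemma}

\begin{proof}
Write $m_j=e^{\im\theta_j(x)}b_j(x)$, with $\theta_j$ affine and $b_j=\Phi_j(\cdot-y_j)$. The terms $Vm_j$ are handled by $\|Vb_j\|_{H^1}\lesssim\Theta$. For independent angles $\theta\in\mathbb T^{N+1}$ consider
\[
J(\theta,x)=f\Big(\sum e^{\im\theta_j}b_j(x)\Big)-\sum f\big(e^{\im\theta_j}b_j(x)\big).
\]
Every $\theta$--derivative of $J$ is a smooth function of $(b_0,\dots,b_N)$ that vanishes when at most one $b_j$ is nonzero. So this derivative and its $x$--gradient are $O(\sum_{j<k}\la x-y_j\ra^{-4}\la x-y_k\ra^{-4})$, and its $H^1$ norm is $O(\Theta)$. Therefore
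\[
J=\sum_{\mathbf k\in\mathbb Z^{N+1}}e^{\im\mathbf k\cdot\theta}J_{\mathbf k}(x),\qquad \sum_{\mathbf k}\la\mathbf k\ra\|J_{\mathbf k}\|_{H^1}\lesssim\Theta .
\]
Now substitute $\theta=\theta(x)$ and use the invariance of $\|\cdot\|_{\mathcal A}$.
\end{proof}

\subsection{Set up for the discrete modes}

\begin{lemma}\label{lem:disc}
We have $|\mu_j|\lesssim\delta\fn+\Theta$. For the functionals $\cJ$ of \eqref{eq:tauJ},
\begin{equation}\label{eq:J}
\frac d{dt}\cJ(m_j)=\Omega(\xi_j,\cR_j'\tau_\cJ)+O\big(|\tau_\cJ|(\fn^2+\Theta)\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $j$ and $\tau$, and consider the tangent vector field $\mathbf Y=g\sT_j(q)\tau$ on $\mathcal M_j$. Write \eqref{eq:eta0} as
\[
\dot\eta=DF_j(m_j)\eta+g_j(\cR_j-\sT_j\mu_j)+\mathcal N_j .
\]
Then $\mathcal N_j$ consists of the remainder in \eqref{eq:taylor}, of $(f'(U)-f'(m_j))\eta$, of $\mathcal I$, of $V\eta$ if $j\ge1$, and of the $g_k(\cR_k-\sT_k\mu_k)$ with $k\ne j$. Since $p<r$, Lemma \ref{lem:I} and \eqref{eq:overlap} give
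\[
|\Omega(\mathcal N_j,\mathbf Y)|\lesssim|\tau|\Big(\fn^2+\Theta+\min(\Theta,\epsilon)\sum_k|\mu_k|\Big).
\]
We differentiate $\Omega(\eta,\mathbf Y)=0$ in time. The Hessian of the energy is symmetric, so
\[
\Omega(DF_j\eta,\mathbf Y)=-\Omega(\eta,DF_j\mathbf Y)=-\Omega(\eta,D\mathbf X\,\mathbf Y)-\Omega(\xi_j,\cR_j'\tau).
\]
By \eqref{eq:mu}, $\frac d{dt}\mathbf Y=D\mathbf Y\,\mathbf X+g_jO(|\mu_j||\tau|)$. The bracket $D\mathbf Y\,\mathbf X-D\mathbf X\,\mathbf Y$ is tangent to $\mathcal M_j$, hence $\Omega$--orthogonal to $\eta$. Also $\Omega(g_j\cR_j,\mathbf Y)=0$. What remains is
\begin{equation}\label{eq:modeq}
\Omega(\sT_j\tau,\sT_j\mu_j)=\Omega(\xi_j,\cR_j'\tau)+\Omega(\mathbf Y,\mathcal N_j)+O(\fn|\mu_j||\tau|).
\end{equation}
The form on the left is nondegenerate and $\cR_j'=O(\delta)$. Summing over $j$ and absorbing $(\fn+\epsilon)\sum|\mu_k|$, we get $|\mu_j|\lesssim\delta\fn+\Theta\lesssim1$. So the last two terms in \eqref{eq:modeq} are $O(|\tau|(\fn^2+\Theta))$. For $\tau=\tau_\cJ$, the left side of \eqref{eq:modeq} is $\frac d{dt}\cJ(m_j)$, by \eqref{eq:mu}, \eqref{eq:tauJ} and Lemma \ref{lem:red}(3).
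\end{proof}

\subsection{Set up for $\eta$}

Split $\mu_j=\mu_j'+\mu_j''$ with $|\mu'_j|\lesssim\delta\fn$ and $|\mu_j''|\lesssim\Theta$, and put $\cE_2=-\im\mathcal I-\sum g_j\sT_j\mu_j''$.

\begin{lemma}\label{lem:eta}
We have
\begin{equation}\label{eq:eta}
\dot\eta=\im\Delta\eta+\sum_jg_j(W_j\xi_j+\bG_jZ_j)+\cE_1+\cE_2,
\end{equation}
where
\begin{gather*}
\|\cE_1\|_{L^{6/5}}\lesssim\delta\Big(\|\eta\|_{L^6}+\sum_j|Z_j|+\Theta\Big),\qquad \|\cE_1\|_{L^{r'}}\lesssim\delta^2+\delta\Theta,\\
\|\cE_2\|_{\mathcal A}+\mathbf v^{-1}\|\nabla\cE_2\|_{L^2}\lesssim\Theta .
\end{gather*}
\end{lemma}

\begin{proof}
The bound for $\cE_2$ follows from Lemma \ref{lem:I}. Up to factors $-\im$, the term $\cE_1$ is the sum of the remainder in \eqref{eq:taylor} and of the localized terms
\[
\Big(f'(U)-\sum f'(m_j)\Big)\eta,\quad g_j\big(f'(\Phi_j)-f'(\phi_j)\big)\xi_j,\quad g_j(\cR_j-\bG_jZ_j-\sT_j\mu_j').
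\]
In $L^{6/5}\cap L^{r'}$ these are $O(\Theta\fn)$, $O(\delta\fn)$ and $O(\delta|Z_j|+\delta\fn)$ respectively. For the remainder use H\"older's inequality. For $2\le s\le p-1$,
\[
\||\eta|^{s+1}\|_{L^{6/5}}\le\|\eta\|^s_{L^{3s/2}}\|\eta\|_{L^6},\qquad \||\eta|^{s+1}\|_{L^{r'}}=\|\eta\|^{s+1}_{L^{(s+1)r'}},
\]
and both $3s/2$ and $(s+1)r'$ lie in $[3,r]$. The term $|U||\eta|^2$ is $O(\delta\|\eta\|_{L^6})$ in $L^{6/5}$ and $O(\delta^2)$ in $L^{r'}$.
\end{proof}

\section{Bootstrapping}

For a decomposition on $[0,T]$ that starts from the one in Lemma \ref{lem:mod}, set
\begin{align*}
\mathbf N(T)={}&\|\eta\|_{L^2_tL^6}+\|\eta\|_{L^\infty_t(L^3\cap L^r)}+\|\Theta\|_{L^1_t}\\
&+\sum_j\big(\|Z_j\|_{L^2_t}+\|q_j-q_{j*}\|_{L^\infty_t}+\|v_j-v_{j*}\|_{L^\infty_t}\big).
\end{align*}
Theorem \ref{thm:main} is a consequence of the following proposition.

\begin{proposition}\label{prop:boot}
For every large enough $C_0$ there is $\varepsilon_0>0$ with the following property. Suppose that $0<\epsilon\le\varepsilon_0\nu$, that the parameters are separated on $[0,T]$, and that $\mathbf N(T)\le\delta:=C_0\epsilon$. Then on $[0,T]$:
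\begin{itemize}
\item[(1)] $\mathbf N(T)\le\delta/2$ and $\operatorname{dist}(y_j-y_k,\mathsf C_{jk})\le1/2$;
\item[(2)] in the norm of $L^2_tL^{6/5}+L^1_tL^2$, $(\partial_t-\im\Delta)\eta$ is $O(\delta)$ and $(\partial_t-\im\Delta)\nabla\eta$ is $O(\mathbf v\delta+\|\nabla h_0\|_{L^2})$.
\end{itemize}
\end{proposition}

\subsection{Proof that Proposition \ref{prop:boot} implies Theorem \ref{thm:main}}

The case $\epsilon=0$ is trivial. Otherwise, by Lemma \ref{lem:mod} the hypotheses of the proposition hold for small $T$ if $C_0$ is large. While they hold, the parameters have bounded derivatives by Lemma \ref{lem:disc}, and $\eta$ is bounded in $L^\infty_tH^1\cap L^2_tW^{1,6}$ by (2) and the Strichartz estimates. So the solution and its decomposition can be continued. By (1) and continuity, all the bounds hold on $[0,\infty)$.

From (2) and Lemma \ref{lem:mod} we get \eqref{eq:Str} for $R=\eta-e^{\im t\Delta}h_0$. We also get that $e^{-\im t\Delta}\eta(t)$ converges in $H^1$ to some $h_+$ with $\|h_+-h_0\|_{L^2}\lesssim\epsilon$. In particular $\fn\to0$. The function $\Theta$ is integrable and Lipschitz, so $\Theta\to0$, and therefore $\mu_j\to0$. Similarly $Z_j\to0$, being square integrable and Lipschitz. By \eqref{eq:J} and Lemma \ref{lem:red}(3), $\cQ(m_j)$ and $\mathcal V(m_j)$ have integrable derivatives, so they converge.

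For a ground state, $Z_j\to0$ gives $z_j\to0$. Since
\begin{equation}\label{eq:QV}
\cQ(m_j)=\cQ(\phi_{j,\omega_j})+O(|z_j|),\qquad \mathcal V(m_j)=v_j+O(|z_j|),
\end{equation}
the parameters $\omega_j$ and $v_j$ converge. The limits of $\dot y_j$ and $\dot\vartheta_j$ follow from \eqref{eq:gal} and \eqref{eq:mu}.

In case (S), let $e_l>e_k$. For large $s\in\mathbb N$ we have $(s+1)e_l-se_k>0$, so $|z_l|^{s+1}|z_k|^s\lesssim|Z|$. Hence $z_lz_k\to0$ for all $l\ne k$. As $\cQ(m_0)\sim|z|^2$ converges and $z$ is continuous, all the components of $z$ but at most one, say $z_l$, tend to $0$. The function $\cQ(Q_{l,w})$ is strictly increasing in $|w|$, so $|z_l|$ converges. This proves \eqref{eq:scatt} with $w=z_l$. \qed

\begin{remark}
With one eigenvalue we have $\cR_0=0$, and \eqref{eq:modeq} gives $|\dot w+\im E_{1,w}w|\lesssim\fn^2+\Theta\in L^1$. So $w(t)\exp(\im\int_0^tE_{1,w})$ converges, as in \cite{CM}.
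\end{remark}

\section{Proof of Proposition \ref{prop:boot}}\label{sec:pf}

All time norms are taken on $[0,T]$. Implicit constants do not depend on $C_0$ or $T$, and $o(1)$ denotes a function of $\delta$ that tends to $0$ with $\delta$. We write
\[
\varrho=\sqrt{\epsilon\delta}+o(1)\delta,
\]
where the $o(1)$ may change from line to line. Thus $\epsilon\le\varrho\lesssim\delta$.

\begin{lemma}\label{lem:path}
We have $\|\Theta\|_{L^1}\lesssim\epsilon$ and $\operatorname{dist}(y_j-y_k,\mathsf C_{jk})\le1/2$. Moreover
\begin{equation}\label{eq:path}
|\gamma_j-(\omega_{j*},0,0)|+|\dot y_j-v_{j*}|\lesssim\delta+\Theta .
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{eq:path} follows from \eqref{eq:mu} and Lemmas \ref{lem:red}(1) and \ref{lem:disc}. Put $v=v_{j*}-v_{k*}$. Since $\|\Theta\|_{L^1}\le\delta$, we can write $y_j-y_k=\tilde y+O(\delta)$, with $\tilde y(0)=y_{j*}-y_{k*}$ and $|\dot{\tilde y}-v|\le C\delta$. For small $\varepsilon_0$ we have $C\delta\le\nu$, so $\tilde y(t)\in\mathsf C_{jk}$. Further, $s=\tilde y\cdot v/|v|$ increases at speed at least $|v|/2$. Therefore
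\[
\int_0^T\la y_j-y_k\ra^{-2}dt\lesssim\frac1{|v|}\int_\R\frac{ds}{1+d_{jk}^2+s^2}\lesssim\epsilon .\qedhere
\]
\end{proof}

As $\Theta\lesssim1$, we also have $\|\Theta\|_{L^s}\lesssim\epsilon^{1/s}$ for $1\le s<\infty$. In the next three lemmas we fix $j$ and often omit it.

\begin{lemma}\label{lem:Z}
We have $\dot Z=AZ+\mathfrak e$, with
\[
\|\mathfrak e\|_{L^2}+\|BZ\|_{L^2}+\|Z\|_{L^\infty}=o(1)\delta .
\]
\end{lemma}

\begin{proof}
We have $|Z|\lesssim\delta^2$. By Lemmas \ref{lem:red}(2) and \ref{lem:disc}, $\dot Z=(A+B)Z+\mathfrak e_0$ with $|\mathfrak e_0|\lesssim\delta(|Z|+|\mu|)$. Hence $\|\mathfrak e_0\|_{L^2}\lesssim\delta^{3/2}$, and it remains to bound $BZ$.

The matrix $e^{-tA}$ is unitary and commutes with $B$. So $\tilde Z=e^{-tA}Z$ satisfies $B^k\tilde Z=\partial_tB^{k-1}\tilde Z+O(|\mathfrak e_0|)$. Put $a_k=\|B^kZ\|_{L^2}\lesssim\delta$. Pairing with $B^k\tilde Z$ and integrating by parts gives
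\[
a_k^2\le a_{k-1}a_{k+1}+C\delta^{5/2}\qquad(k\ge1).
\]
Since $a_k=0$ for large $k$, a descending induction yields $a_1=o(1)\delta$.
\end{proof}

\begin{lemma}\label{lem:loc}
We have $\|\xi_j-Y_jZ_j\|_{L^2_tL^{2,-\kappa}}\lesssim\epsilon+o(1)\delta$.
\end{lemma}

\begin{proof}
Let
\[
\eta_{\rm in}=e^{\im t\Delta}\eta(0)+\int_0^te^{\im(t-s)\Delta}(\cE_1+\cE_2)\,ds .
\]
Lemma \ref{lem:eta} gives $\|\cE_1\|_{L^2_tL^{6/5}}\lesssim\delta^{3/2}$ and $\|\cE_2\|_{L^1_tL^2}\lesssim\epsilon$. So $\|\eta_{\rm in}\|_{L^2_tL^6}\lesssim\epsilon+\delta^{3/2}$. With the operators \eqref{eq:Tjk} below, Duhamel's formula for \eqref{eq:eta} reads
\[
\xi_j=g_j^{-1}\eta_{\rm in}+\sum_k\mathcal T_{jk}(W_k\xi_k+\bG_kZ_k).
\]
The sources are $O(\delta)$ in $L^2_tL^{2,\kappa}$. By Proposition \ref{prop:lin} we get $\xi_j=\sigma+\zeta$, where
\[
\zeta=\int_0^te^{\im(t-s)(\Delta-\omega_*)}(W\xi_j+\bG Z)\,ds,\qquad \|\sigma\|_{L^2_tL^{2,-\kappa}}\lesssim\epsilon+o(1)\delta .
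\]
Now $\zeta$ solves the autonomous equation $\dot\zeta=\cL\zeta+W\sigma+\bG Z$ with $\zeta(0)=0$. Hence
\[
\xi_j=\sigma+P_d(\xi_j-\sigma)+\int_0^te^{(t-s)\cL}P_cW\sigma\,ds+\int_0^te^{s\cL}\bG Z(t-s)\,ds .
\]
The orthogonality in \eqref{eq:dec} and $\sT(q)=\sT(q_*)+O(\delta)$ imply $P_d\xi_j=O(\delta\fn)$. By Proposition \ref{prop:decay} and Young's inequality, the first three terms are thus $O(\epsilon+o(1)\delta)$ in $L^2_tL^{2,-\kappa}$.

We compare the last term with $YZ(t)$. Fix $M\ge1$. For $t\le M$ both are $O(\|Z\|_{L^\infty})$. For $t\ge M$, the parts $s\ge M$ of the two integrals contribute $O(M^{-1/2}\delta)$ to the norm. For $s\le M$ we use
\[
|Z(t-s)-e^{-sA}Z(t)|\le\int_{t-M}^t|\mathfrak e| .
\]
Altogether the difference has norm $O\big(M^{-1/2}\delta+M(\|\mathfrak e\|_{L^2}+\|Z\|_{L^\infty})\big)$. By Lemma \ref{lem:Z} this is $o(1)\delta$ if $M\to\infty$ slowly enough as $\delta\to0$.
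\end{proof}

\begin{lemma}\label{lem:fgr}
We have $\|Z_j\|_{L^2}+\|q_j-q_{j*}\|_{L^\infty}+\|v_j-v_{j*}\|_{L^\infty}\lesssim\varrho$.
\end{lemma}

\begin{proof}
By \eqref{eq:J}, Lemma \ref{lem:red}(4) and the last three lemmas,
\[
\frac d{dt}\cK(m)=\Omega(YZ,\bG'Z)+\mathfrak r,\qquad \|\mathfrak r\|_{L^1}\lesssim\epsilon\delta+o(1)\delta^2 .
\]
Differentiation along the unitary flow $e^{tA}$ is a semisimple operator on real quadratic forms. The projection onto its kernel is the time average. So there is a quadratic form $b$ with
\[
-\Omega(YZ,\bG'Z)=\Gamma(Z)+Db(Z)AZ=\Gamma(Z)+\frac d{dt}b(Z)-Db(Z)\mathfrak e .
\]
By Lemma \ref{lem:Z}, the integral of the last two terms is $o(1)\delta^2$. We integrate in time and use $\cK(m)\sim|z|^2$, $|z(0)|\lesssim\epsilon$ and \eqref{eq:FGR}. This gives
\[
|z(t)|^2+\int_0^t|Z|^2\,ds\lesssim\epsilon\delta+o(1)\delta^2 .
\]
By \eqref{eq:J} and Lemma \ref{lem:red}(3), $\cQ(m)$ and $\mathcal V(m)$ vary by $O(\delta^2+\epsilon)$. Then \eqref{eq:QV} and (H3) give the bounds for $\omega$ and $v$.
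\end{proof}

Set $\tilde\eta=\eta-e^{\im t\Delta}\eta(0)$ and $\sH=\sum g_j(W_j\xi_j+\bG_jZ_j)+\cE_1$, so that $(\partial_t-\im\Delta)\tilde\eta=\sH+\cE_2$.

\begin{lemma}\label{lem:rad}
We have $\|\sH\|_{L^2_tL^{6/5}}+\|\eta\|_{L^2_tL^6}+\|\tilde\eta\|_{L^\infty_tL^2}\lesssim\varrho$. If $p<5$, also $\|\tilde\eta\|_{L^\infty_tL^r}\lesssim\varrho$.
\end{lemma}

\begin{proof}
Lemmas \ref{lem:loc} and \ref{lem:fgr} give $\|\xi_j\|_{L^2_tL^{2,-\kappa}}\lesssim\varrho$, and so the bound for $\sH$. The next two bounds follow from the Strichartz estimates. Consequently
\[
\|\xi_j\|_{L^\infty_tL^{2,-\kappa}}\lesssim\|\tilde\eta\|_{L^\infty_tL^2}+\|\eta(0)\|_{\mathcal D}\lesssim\varrho,\qquad \|\sH(t)\|_{L^{r'}}\lesssim\varrho+\delta\Theta(t).
\]
Let $p<5$. We split the Duhamel integral for $\tilde\eta(t)$ into three parts, and use $\|e^{\im t\Delta}\|_{L^{b'}\to L^b}\lesssim|t|^{3/b-3/2}$.

The contribution of $\cE_2$ is $O(\|\cE_2\|_{L^1_t\mathcal A})=O(\epsilon)$ in $L^2\cap L^6$.

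The contribution of $\sH(s)$ with $s\le t-1$ is $O(\varrho)$ in $L^2$ by the Strichartz estimates. In $L^6$ it is bounded by $C\int_0^{t-1}(t-s)^{-1}\|\sH(s)\|_{L^{6/5}}ds\lesssim\varrho$.

The remaining part is bounded in $L^r$ by
\[
C\int_{(t-1)_+}^t(t-s)^{3/r-3/2}\big(\varrho+\delta\Theta(s)\big)ds\lesssim\varrho+o(1)\delta .
\]
Here we used $3/2-3/r<1$, H\"older's inequality, and the smallness of $\Theta$ in Lebesgue spaces with finite exponent.
\end{proof}

\begin{lemma}\label{lem:grad}
With $\mathfrak c=\|\nabla e^{\im t\Delta}\eta(0)\|_{L^2_tL^6}$, we have
\[
\|(\partial_t-\im\Delta)\nabla\eta\|_{L^2_tL^{6/5}+L^1_tL^2}\lesssim\mathfrak c+\mathbf v\varrho .
\]
\end{lemma}

\begin{proof}
By the local theory, the quantities
\[
\mathfrak a=\|\nabla\eta\|_{L^2_tL^6},\qquad \mathfrak b=\sum_j\|\la x-y_j\ra^{-\kappa}\nabla\eta\|_{L^2_tL^2}
\]
are finite. Differentiating \eqref{eq:eta0} gives $(\partial_t-\im\Delta)\nabla\eta=-\im(V+f'(U+\eta))\nabla\eta+\cE_3$, with
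\[
\cE_3=-\im\eta\nabla V-\im\big(f'(U+\eta)-f'(U)\big)\nabla U+\nabla\sum g_j(\cR_j-\sT_j\mu_j')+\nabla\cE_2 .
\]
Since $|f'(U+\eta)-f'(U)|\lesssim|\eta|+|\eta|^{p-1}$, the first three terms are $O(\mathbf v(\fn+\sum|Z_j|))$ in $L^{6/5}$. Hence $\cE_3=O(\mathbf v\varrho)$ in $L^2_tL^{6/5}+L^1_tL^2$. Next,
\[
|V|+|f'(U+\eta)|\lesssim\sum_k\la x-y_k\ra^{-2\kappa}+|\eta|^2+|\eta|^{p-1}.
\]
So we can write
\begin{equation}\label{eq:gradeq}
(\partial_t-\im\Delta)\nabla\eta=\sum_kg_k\sH_k+\cE_4,
\end{equation}
with $\|\sH_k\|_{L^2_tL^{2,\kappa}}\lesssim\mathfrak b$ and $\|\cE_4\|_{L^2_tL^{6/5}+L^1_tL^2}\lesssim\mathbf v\varrho+\delta^2\mathfrak a$. The Strichartz estimates give
\[
\mathfrak a\lesssim\mathfrak c+\mathbf v\varrho+\mathfrak b .
\]

To bound $\mathfrak b$, take $\chi$, $\chi_k$, $M$ and $K$ as in Sect.~\ref{sec:disp}, and put $\Pi=\chi(-\im\nabla/(2K+\mathbf v))$. This operator is bounded on all Lebesgue spaces, uniformly in $K$ and $\mathbf v$, and $(1-\Pi)\chi_k=0$. By Lemma \ref{lem:rad},
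\[
\|\Pi\nabla\eta\|_{L^2_tL^6}\lesssim(K+\mathbf v)\varrho .
\]
For $(1-\Pi)\nabla\eta$ we use Duhamel's formula for \eqref{eq:gradeq}. The initial datum and $\cE_4$ contribute $O(\mathfrak c+\mathbf v\varrho+\delta^2\mathfrak a)$ to $\mathfrak b$. The terms $\sH_k(s)$ with $t-s\ge M$ contribute $O(M^{-1/2}\mathfrak b)$, by the $L^1\to L^\infty$ estimate. Those with $t-s\le M$ contribute at most $C_MK^{-1/2}\mathfrak b$, by \eqref{eq:high}.

We fix $M$ large and then $K$ large, and absorb the terms containing $\mathfrak b$ and $\delta^2\mathfrak a$. This gives $\mathfrak a+\mathfrak b\lesssim\mathfrak c+\mathbf v\varrho$, and the lemma follows from \eqref{eq:gradeq}.
\end{proof}

By Lemma \ref{lem:mod}, $\mathfrak c\lesssim\mathbf v\epsilon+\|\nabla h_0\|_{L^2}$. So Lemmas \ref{lem:rad} and \ref{lem:grad} prove claim (2).

If $p=5$, then $\mathfrak c\le\|\eta(0)\|_{\mathcal D}\lesssim\epsilon$, and constants may depend on $\mathbf v$. Lemma \ref{lem:grad} then gives $\|\tilde\eta\|_{L^\infty_tL^6}\lesssim\|\nabla\tilde\eta\|_{L^\infty_tL^2}\lesssim\varrho$. Thus $\|\eta\|_{L^\infty_t(L^3\cap L^r)}\lesssim\varrho$ for all $p\in[3,5]$. Collecting Lemmas \ref{lem:path}, \ref{lem:fgr} and \ref{lem:rad},
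\[
\mathbf N(T)\le C_1\big(C_0^{-1/2}+o(1)\big)\delta,
\]
with $C_1$ independent of $C_0$. Choosing $C_0\ge16C_1^2$ and then $\varepsilon_0$ small proves claim (1). \qed

\section{Linear dispersion}\label{sec:disp}

This section uses only \eqref{eq:path}, the bound $\|\Theta\|_{L^1}\le\delta$ and properties of the free group. Define
\begin{equation}\label{eq:Tjk}
\begin{aligned}
\mathcal T_{jk}\sH(t)&=\int_0^tg_j(t)^{-1}e^{\im(t-s)\Delta}g_k(s)\sH(s)\,ds,\\
\mathcal T_j^0\sH(t)&=\int_0^te^{\im(t-s)(\Delta-\omega_{j*})}\sH(s)\,ds .
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:lin}
As operators from $L^2_tL^{2,\kappa}$ to $L^2_tL^{2,-\kappa}$, both $\mathcal T_{jj}-\mathcal T_j^0$ and, for $j\ne k$, $\mathcal T_{jk}$ have norm $o(1)$. This is uniform in $T$, in the positions and in the velocities.
\end{proposition}

Fix a smooth function $\chi$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For $K,M\ge1$ put
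\[
\chi_k=\chi\big((-\im\nabla-v_{k*}/2)/K\big),\qquad I_k(t)=\int_{(t-M)_+}^te^{\im(t-s)\Delta}g_k(s)\sH(s)\,ds .
\]

\begin{lemma}\label{lem:hl}
With $\mathfrak h(t)=\|\sH\|_{L^2(((t-M)_+,t),L^{2,\kappa})}$, we have
\[
\|(1-\chi_k)I_k(t)\|_{L^2}\le C_MK^{-1/2}\mathfrak h(t),\qquad \|\la x-y_k(t)\ra\chi_kI_k(t)\|_{L^2}\le C_{M,K}\mathfrak h(t).
\]
\end{lemma}

\begin{proof}
Fix $t$. Applying a free motion, we may assume $v_{k*}=0$ and $y_k(t)=0$. By \eqref{eq:path}, $|y_k(s)|\lesssim M$ on the interval of integration. So $\|g_k(s)\sH(s)\|_{L^{2,\kappa}}\le C_M\|\sH(s)\|_{L^{2,\kappa}}$. The first bound now follows by duality from Kato's smoothing estimate \cite{KY},
\[
\|\la x\ra^{-1}|\nabla|^{1/2}e^{\im t\Delta}h\|_{L^2_tL^2}\lesssim\|h\|_{L^2}.
\]
The second holds because $e^{\im s\Delta}\chi(-\im\nabla/K)$ is bounded on $L^{2,1}$, uniformly for $|s|\le M$.
\end{proof}

Since $\|\mathfrak h\|_{L^2_t}\le M^{1/2}\|\sH\|_{L^2_tL^{2,\kappa}}$, it follows that
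\begin{equation}\label{eq:high}
\|(1-\chi_k)I_k\|_{L^2_tL^2}\le C_MK^{-1/2}\|\sH\|_{L^2_tL^{2,\kappa}} .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
The operators under the integrals in \eqref{eq:Tjk} have norm $O(\la t-s\ra^{-3/2})$ from $L^{2,\kappa}$ to $L^{2,-\kappa}$. So the region $t-s\ge M$ contributes $O(M^{-1/2})$, and the region $t-s\le1/M$ contributes $O(1/M)$.

Let $j\ne k$. We have $\la x-y_j\ra^{-\kappa}\la x-y_k\ra^{-1}\lesssim\Theta^{1/2}$, so Lemma \ref{lem:hl} gives
\[
\|g_j^{-1}\chi_kI_k\|_{L^2_tL^{2,-\kappa}}\le C_{M,K}\|\Theta\|_{L^1}^{1/2}\|\sH\|_{L^2_tL^{2,\kappa}} .
\]
Together with \eqref{eq:high}, this shows
\[
\|\mathcal T_{jk}\|\lesssim M^{-1/2}+C_MK^{-1/2}+C_{M,K}\delta^{1/2}.
\]
We choose first $M$, then $K$, then $\delta$.

Let $j=k$ and $1/M\le t-s\le M$. The operator $g_j(t)^{-1}e^{\im(t-s)\Delta}g_j(s)$ does not change when $g_j$ is multiplied on the left by a free motion. So we may assume that $g_j(s)$ is the identity. Integrating \eqref{eq:gal} with the help of \eqref{eq:path}, we find that the parameters of $g_j(t)$ are within $C_M\delta$ of $(\omega_{j*}(t-s),0,0)$.

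For $t'\ne0$, the operator $\la x\ra^{-\kappa}g^{-1}e^{\im t'\Delta}\la x\ra^{-\kappa}$ is Hilbert--Schmidt. By the explicit formula for its kernel and dominated convergence, it depends continuously on $(g,t')$, hence uniformly so on compact sets. For fixed $M$, the contribution of this region to $\mathcal T_{jj}-\mathcal T_j^0$ therefore tends to $0$ with $\delta$.
\end{proof}

\section{Dropping the hypothesis of weak interaction}

\begin{proof}[Proof of Corollary \ref{cor:open}]
Write $u(T)$ in the form \eqref{eq:data}, with positions $y_j(T)$ and phases $\vartheta_j(T)$. Then $h_0=e^{\im T\Delta}h_++o(1)$ in $H^1$ as $T\to\infty$, with the additional term $\psi(T)$ in case (S). We have $\|e^{\im T\Delta}h_+\|_{\mathcal D}\to0$.

Let $v=v_{j*}-v_{k*}$. The vertex of $\mathsf C_{jk}$ is $Tv+o(T)$, and the component along $v$ increases along every ray of the cone. Hence $d_{jk}\to\infty$.

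If $c$ is small, we therefore have $\epsilon\le\varepsilon_0\nu/2$ at some large time $T$. By continuous dependence on $[0,T]$, every solution that starts close enough to $u(0)$ has $\epsilon\le\varepsilon_0\nu$ at time $T$. Theorem \ref{thm:main} applies to it from that time on.
\end{proof}

\appendix
\section{Existence of profiles}\label{app}

\begin{proposition}
Under {\rm(H1)} and {\rm(H3)--(H5)} there is a profile in the sense of Definition \ref{def:prof}.
\end{proposition}

\begin{proof}
Let $\mathbb P_k$ be the real span of the real and imaginary parts of the monomials $z^\alpha\bar z^{\alpha'}$ of degree $k$ with $\lambda\cdot\alpha<\omega_*$ and $\lambda\cdot\alpha'<\omega_*$. By (H5), every other monomial is divisible by a component of $Z$ or of $\bar Z$. We look for
\[
\Phi=\phi_\omega+\sum_{k=1}^\ell\Phi^{(k)},\qquad X^0=((\omega,0,0),0,0)+\sum_{k=1}^\ell X^{(k)},
\]
where $\Phi^{(k)}$ and $X^{(k)}$ are vector valued elements of $\mathbb P_k$ that depend smoothly on $\omega$. Property (3) holds once the $\mathbb P_k$--component of the Taylor expansion of $F(\Phi)-\sT X^0$ vanishes for each $k\le\ell$.

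Let $\partial$ be differentiation along the field $-\im\lambda z$. On $\mathbb P_k$ it is semisimple, with eigenvalues in $\im(-\omega_*,\omega_*)$. Hence $\cL-\partial$ is an isomorphism from $\mathbb P_k\otimes P_cH^2$ to $\mathbb P_k\otimes P_cL^2$. On $\mathbb P_k\otimes\C^n$ the operator $-\im\lambda-\partial$ is semisimple. Its kernel $\mathcal Z_k$ consists of the maps that commute with $e^{-\im t\lambda}$, and its range $\mathcal Z_k'$ is a complement of $\mathcal Z_k$. Therefore
\begin{equation}\label{eq:hom}
(\Phi^{(k)},X^{(k)})\mapsto(\cL-\partial)\Phi^{(k)}-\sT(q_*)X^{(k)}
\end{equation}
is an isomorphism onto $\mathbb P_k\otimes L^2$, if we require
\[
\Phi^{(k)}\in(\mathbb P_k\otimes P_cH^2)\oplus\Psi\mathcal Z_k',\qquad X^{(k)}_z\in\mathcal Z_k .
\]
Indeed, the components $X^{(k)}_\gamma$ and $X^{(k)}_\omega$ are unrestricted and account for $\mathbb P_k\otimes N_g$.

Let $\cL_\omega$ be the linearization at $\phi_\omega$. The equation in degree one is
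\[
\cL_\omega\Phi^{(1)}-D_z\Phi^{(1)}X_z^{(1)}-\Diamond_{X_\gamma^{(1)}}\phi_\omega-X^{(1)}_\omega\partial_\omega\phi_\omega=0 .
\]
At $\omega_*$ it is solved by $\Phi^{(1)}=\Psi z$ and $X^{(1)}=(0,0,-\im\lambda z)$, and its linearization there is \eqref{eq:hom}. The implicit function theorem gives a smooth solution for $\omega$ near $\omega_*$.

For $k\ge2$ the equation is
\[
\cL_\omega\Phi^{(k)}-D_z\Phi^{(k)}X_z^{(1)}-\sT(\omega,0)X^{(k)}=\text{known terms},
\]
where the right side is determined by the lower degrees. The left side is a small smooth perturbation of \eqref{eq:hom}, so the equation has a smooth solution.

At each step, the constant coefficient operator $\Phi^{(k)}\mapsto\im(\Delta-\omega)\Phi^{(k)}-D_z\Phi^{(k)}X_z^{(1)}$ has a symbol that is elliptic and everywhere invertible. The other terms of the equation are known Schwartz functions, or products of $\Phi^{(k)}$ and $\overline{\Phi^{(k)}}$ with Schwartz functions. By elliptic regularity, $\Phi^{(k)}$ is smooth in $\omega$ with values in Schwartz functions. Properties (1) and (2) hold by construction.
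\end{proof}

\end{document}
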